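# Superrigidity and property (T) for submanifolds of small codimension in locally symmetric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be an irreducible bounded symmetric domain of dimension $n$ and of large rank. Let $Y$ be a compact complex manifold immersed in a quotient of $\Omega$, with codimension at most $n/4$ and Zariski dense monodromy. We prove that $\pi_1(Y)$ is superrigid in the sense of Margulis and has Kazhdan's property (T). No assumption is made on the normal bundle. It is even enough that the universal cover of $Y$ be equivariantly immersed in $\Omega$: the monodromy then lies in an arithmetic lattice. Superrigidity and property (T) can fail from codimension $n/2$ on.

## 1. Introduction

A classical theme of projective geometry is that a submanifold of small codimension inherits the topology of the ambient space. By the theorems of Barth–Larsen and Fulton–Hansen ([BL], [FH]), a compact manifold immersed in $\mathbb P^n$ with codimension less than $n/2$ is simply connected. Sommese [So] and Kim–Wolfson [KW] proved results of the same type for submanifolds of the other compact Hermitian symmetric spaces. All these theorems rest on the positivity of the ambient tangent bundle.

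For a quotient $X=\Omega/\Gamma$ of a bounded symmetric domain the tangent bundle is seminegative. The Lefschetz theorems which apply here take positivity of the submanifold, or of its normal bundle, as a hypothesis ([No], [NR], [Li]). Frączyk and Lowe [FL] treat fibres of small codimension without such a hypothesis, but their conclusion concerns the image of the fundamental group in $\Gamma$, not the group itself.

The properties which a submanifold could hope to inherit are the following.

**Theorem 1.1** (Kazhdan [Ka], Margulis [Ma]). *Let $\Omega$ be irreducible of rank at least two, and let $\Gamma$ be a lattice in $G=\mathrm{Aut}(\Omega)^0$. Then $\Gamma$ has property (T). Every homomorphism from $\Gamma$ to an adjoint simple complex algebraic group, with unbounded Zariski dense image, extends to $G$.*

We ask whether Theorem 1.1 holds for the fundamental group of a submanifold of small codimension in $X$, regardless of its normal bundle. To our knowledge this has been open in every positive codimension. The closest earlier results are in codimension zero: Mok's metric rigidity theorems ([M1], [M2], [M4]), and their application to Higgs bundles by He, Liu and Mok [HLM].

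Throughout, $\Omega$ is irreducible, of dimension $n$ and rank $r\ge2$. We denote by $\mathbf G$ the complexification of $G$, an adjoint simple group.

**Standing assumption.** $Y$ is a compact connected complex manifold, $\rho:\pi_1(Y)\to G$ is a homomorphism whose image is Zariski dense in $\mathbf G$, and $f:\tilde Y\to\Omega$ is a $\rho$-equivariant holomorphic immersion of codimension $c$.

We do not assume that the image of $\rho$ is discrete.

A tangent vector of $\Omega$ has a rank between $0$ and $r$ (see section 2). Let $q_k$ be the dimension of the null space of the bisectional curvature at a vector of rank $k$. Let $d_k$ be the largest dimension of a linear space of vectors of rank at most $k$. Our condition on the codimension is

$$(*)\qquad c\le d_l\quad\text{and}\quad 2c\le q_{l+2}\qquad\text{for some } 0\le l\le r-2 .$$

For the matrix domains we have the following table. The bounds on $d_k$ come from matrices supported on the first few rows (type I), or rows and columns (types II and III).

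| $\Omega$ | $n$ | $r$ | $q_k$ | $d_k\ge$ |
|---|---|---|---|---|
| $I_{a,b}$, $a\le b$ | $ab$ | $a$ | $(a-k)(b-k)$ | $kb$ |
| $II_a$ | $\binom a2$ | $\lfloor a/2\rfloor$ | $\binom{a-2k}2$ | $n-\binom{a-k}2$ |
| $III_a$ | $\binom{a+1}2$ | $a$ | $\binom{a-k+1}2$ | $n-\binom{a-\lfloor k/2\rfloor+1}2$ |

For $l=\lfloor 0.28\,r\rfloor$ and $r$ large, the table gives $d_l>n/4$ and $q_{l+2}>n/2$. Hence **$(*)$ holds for all $c\le n/4$ once the rank is large enough**. It also holds for hypersurfaces whenever $r\ge5$, and for instance for $c\le18$ in $I_{10,10}$.

**Theorem 1.2.** *Assume $(*)$.*

1. *Every reductive complex representation of $\pi_1(Y)$ is rigid and integral. Every reductive representation over a non-archimedean local field is bounded.*
2. *Let $H$ be an adjoint simple complex algebraic group, and let $\tau:\pi_1(Y)\to H$ have unbounded Zariski dense image. Then $\tau=\varphi\circ\rho$ for an isomorphism of algebraic groups $\varphi:\mathbf G\to H$.*
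3. *If the image of $\tau$ is only assumed Zariski dense, then some Galois conjugate of $\tau$ has this form.*

**Theorem 1.3.** *Assume $(*)$. Then $\pi_1(Y)$ has property (T).*

Both theorems concern all of $\pi_1(Y)$, including the kernel of $\rho$. It follows from Theorem 1.2 that an ambient locally symmetric variety exists, and that it can be recovered from $Y$ up to commensurability.

**Corollary 1.4.** *Assume $(*)$.*

1. *The image of $\rho$ lies in an arithmetic lattice $\Gamma\subset G$, so that $f$ descends to a map $Y\to\Omega/\Gamma$.*
2. *Let $f':\tilde Y\to\Omega'$ be a holomorphic map to an irreducible bounded symmetric domain, equivariant for a Zariski dense homomorphism to $\mathrm{Aut}(\Omega')^0$. Then $f'=\Phi\circ f$ for a biholomorphism $\Phi:\Omega\to\Omega'$.*

The bound $n/4$ is optimal up to a factor of two: Theorems 1.2 and 1.3 fail for $n/2\le c\le n-2$ (Example 7.3). We do not decide the intermediate range, nor whether $\rho$ is injective. For $r\le 3$, condition $(*)$ forces $c=0$.

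The proof runs as follows.

1. The vectors of low rank tangent to $Y$ form characteristic subvarieties of the tangent bundle. The zeros of the curvature define on each of them a foliation with leaves of positive dimension.
2. By Mok's integral formula, symmetric differentials, Higgs fields and Hilbert space valued 1-forms are constant along these leaves (section 2).
3. For $c=0$ Mok concludes by Moore's ergodicity theorem. No group acts in our situation. Instead we deduce from the Ax–Schanuel theorem that the leaves are Zariski dense, even after lifting to flat bundles (section 3).
4. The tensors in step 2 therefore vanish on the vectors of low rank, and these vectors span the tangent space of $Y$ (sections 4 and 5).

## 2. Characteristic cones and their null foliations

Let $\Omega\subset T=\mathbb C^n\subset\check\Omega$ be the Harish-Chandra and Borel embeddings. The group $\mathbf G$ acts on $\check\Omega$ and contains the translations of $T$. The stabilizer of $0$ acts on the tangent space $T$ through a connected reductive subgroup $\mathbf K\subset GL(T)$ of $\mathbf G$.

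As in [CD], we view the curvature at $0$ as an endomorphism $\sigma$ of $T\otimes T^\vee\cong T\otimes\bar T$, and we look at the decomposable tensors in its kernel. Put
$$D(x,y)=\sigma(x\otimes\bar y)\in\mathrm{End}(T),\qquad\{x,y,z\}=D(x,y)z .$$
We normalize $\sigma$ so that this is the Jordan triple product of $\Omega$. Then $D(x,y)$ is a negative multiple of the curvature operator $R(x,\bar y)$.

**Definition 2.1.** The *null space* of $\alpha\in T$ is $\mathcal N_\alpha=\{\zeta\in T:\ \alpha\otimes\bar\zeta\in\ker\sigma\}$.

We recall some standard facts ([Lo], [M2]).

* **(a)** The triple product is symmetric and bilinear in $x,z$. One has $D(x,y)^*=D(y,x)$ and $D(x,x)\ge0$.
* **(b)** The $D(x,y)$ span the Lie algebra of $\mathbf K$. The vector fields $z\mapsto\{z,y,z\}$ lie in the Lie algebra of $\mathbf G$, and the fields $z\mapsto y-\frac12\{z,y,z\}$ in that of $G$.
* **(c)** $\mathcal N_\alpha=\ker D(\alpha,\alpha)$, and this space is closed under the triple product. By (a), $\zeta\in\mathcal N_\alpha$ if and only if $\alpha\in\mathcal N_\zeta$.
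* **(d)** $\mathbf K$ has $r+1$ orbits $C_0=\{0\},C_1,\dots,C_r$ in $T$. The vectors in $C_j$ are said to have rank $j$. The closure $\bar C_j$, the $j$-th characteristic cone, consists of the vectors of rank at most $j$. The rank is subadditive, and $C_1$ spans $T$.
* **(e)** For $\alpha\in C_j$ one has $\dim\mathcal N_\alpha=q_j$ and $T_\alpha C_j=\operatorname{im}D(\alpha,\alpha)$. If $j<r$, then $\mathcal N_\alpha$ contains a vector $\beta$ of rank one. For such $\beta$, the vector $\alpha+\beta$ has rank $j+1$ and $\mathcal N_{\alpha+\beta}=\mathcal N_\alpha\cap\mathcal N_\beta$. In particular $q_{j+1}<q_j$.

Let $M_j$ be the variety of tangent vectors of $\check\Omega$ of rank $j$. It is homogeneous under $\mathbf G$, and over $T$ it equals $T\times C_j$. For $j\ge1$, let $\mathcal B$ be the $G$-invariant distribution on $M_j|_\Omega$ whose value at $(0,\alpha)$ is $\mathcal N_\alpha\times0$.

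Let $\Theta=i\partial\bar\partial\log|\alpha|^2$, where $|\alpha|$ is the Bergman norm. We regard $\Theta$ as a form on the bundle of tangent lines of $\Omega$.

**Lemma 2.2.** *The distribution $\mathcal B$ is integrable. Its leaf through $(0,\alpha)$ is $(\Omega\cap\mathcal N_\alpha)\times\{\alpha\}$, and the norm is constant on each leaf. The form $\Theta$ is semipositive, and $\mathcal B$ projects isomorphically onto its kernel.*

*Proof.* For $\zeta\in\mathcal N_\alpha$, the field $\zeta-\frac12\{z,\zeta,z\}$ is tangent to $\mathcal N_\alpha$. It commutes with the constant field $\alpha$, because $D(\alpha,\zeta)=0$. Thus $(\Omega\cap\mathcal N_\alpha)\times\{\alpha\}$ is an orbit of the subgroup of $G$ generated by these fields. This orbit is tangent to $\mathcal B$ at one point, hence everywhere, and the norm is constant on it.

The first derivatives of the metric vanish at $0$. So at $(0,[\alpha])$ the form $\Theta$ is the direct sum of the Fubini–Study form of the fibre and of a positive multiple of $\langle D(\alpha,\alpha)\zeta,\zeta\rangle$ on the base. Now use (a), (c) and $G$-invariance. $\square$

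We turn to $Y$. It is projective, since $f^*K_\Omega$ descends to a positive line bundle. Through $df$, the rank, the norm and the form $\Theta$ are defined for tangent vectors of $Y$. We write $\pi:T_Y\to Y$ for the projection, and $\delta$ for a local branch of the map $df$ on $T_Y$.

Fix $l$ as in $(*)$. Let $Z\subset\mathbb P(T_Y)$ be an irreducible component, dominating $Y$, of the locus of tangent lines of rank at most $l+1$. Let $j$ be the rank at its general point.

**Definition 2.3.** The *characteristic component* associated with $Z$ is the variety $W\subset T_Y$ of vectors of rank $j$ lying over smooth points of $Z$. We put $e=\dim M_j-\dim W$.

Thus $W$ is smooth, irreducible and stable under $\mathbb C^*$, and $\delta$ immerses it locally in $M_j$ with codimension $e$.

The variety $Z$ is also a component of the locus of rank at most $j$. Locally, this locus is cut out of $Y\times\mathbb P(\bar C_j)$ by $c$ equations. Hence $\dim W\ge(n-c)+\dim C_j-c$, and
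$$e\le 2c\le q_{l+2}\le q_{j+1}<q_j. \tag{1}$$

For $a\in W$ let $\mathcal D_a=(d\delta)^{-1}(\mathcal B)\subset T_aW$, and let $h$ be the minimum of $\dim\mathcal D_a$. Then
$$h\ge q_j-e>0. \tag{2}$$
On the open set where the minimum is attained, $\mathcal D$ is an integrable smooth distribution of complex subspaces. Its leaves are complex manifolds, which we call *null leaves*.

The next statement is Mok's integral argument ([M1], [M4]), carried out on $Z$.

**Proposition 2.4.** *Let $F\ge0$ be a smooth function on $T_Y$ such that $\log F$ is plurisubharmonic and $F(ta)=|t|^{2d}F(a)$ for some integer $d\ge1$. Then $F$ is constant on every null leaf.*

*Proof.* The function $\psi=\log(1+F(a)/|a|^{2d})$ is smooth on $\mathbb P(T_Y)$, and
$$d\cdot\Theta+i\partial\bar\partial\psi=i\partial\bar\partial\log(|a|^{2d}+F)\ge0 .$$

Put $\nu=\dim Z-h$. By Lemma 2.2, $\mathcal D$ projects isomorphically onto the kernel of $\Theta|_Z$. So $\nu$ is the maximal rank of $\Theta|_Z$.

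Choose a Kähler form $\omega$ on $\mathbb P(T_Y)$. The current $S=[Z]\wedge\Theta^\nu\wedge\omega^{h-1}$ is closed and positive, and $S\wedge\Theta=0$. Therefore $S\wedge i\partial\bar\partial\psi$ is a nonnegative measure. Its mass is zero by Stokes' theorem, so it vanishes. It follows that
$$\int S\wedge i\partial\psi\wedge\bar\partial\psi=-\int\psi\,S\wedge i\partial\bar\partial\psi=0 .$$
Hence $\partial\psi$ vanishes on the kernel of $\Theta|_Z$ wherever the rank is $\nu$. So $\psi$ is constant on null leaves. The same holds for $|a|$ by Lemma 2.2, and thus for $F$. $\square$

## 3. Zariski density of the null leaves

Let $P=(\tilde Y\times\mathbf G)/\pi_1(Y)$ be the flat principal bundle defined by $\rho$. By GAGA, $P$ and its connection are algebraic. So is the equivariant map
$$P\to\check\Omega,\qquad (y,g)\mapsto g^{-1}f(y).$$
We write points of flat bundles in a local flat trivialization, in which the horizontal leaves are the sets $g=\text{const}$.

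We use the Ax–Schanuel theorem of Blázquez-Sanz, Casale, Freitag and Nagloo. Unlike the version for Shimura varieties [MPT], it needs no discreteness. We state it for semisimple groups, which are sparse in the sense of [BCFN].

**Theorem 3.1** ([BCFN, Theorem A]). *Let $W$ be a smooth irreducible complex variety and $L$ a connected semisimple group. Consider an algebraic flat principal $L$-bundle on $W$ with Zariski dense monodromy. Let $U\subset W$ be an irreducible analytic germ, and suppose that a horizontal lift of $U$ lies in an algebraic subvariety of dimension less than $\dim U+\dim L$. Then $U$ lies in a proper irreducible subvariety $W'\subset W$ such that the monodromy over $W'_{\rm reg}$ is not Zariski dense.*

We shall also use a standard fact: a dominant morphism of smooth irreducible varieties induces a map of fundamental groups whose image has finite index.

Lemma 7.1 provides a countable union $\Sigma$ of proper subvarieties of $Y$ such that $\rho$ remains Zariski dense on every subvariety of positive dimension not contained in $\Sigma$. Combining these statements, we obtain:

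**Corollary 3.2.** *Let $W$ be smooth and irreducible, and let $W\to Y$ be dominant. Let $U\subset W$ be an irreducible germ at a point over $Y\setminus\Sigma$, not contained in a fibre. Then the Zariski closure of $U\times\{1\}$ in $P|_W$ has dimension at least $\dim U+\dim\mathbf G$.*

Let now $W$ be either a characteristic component, or the zero section of $T_Y$. In the second case $j=0$ and $e=c$. The map
$$\Delta:P|_W\to M_j,\qquad(a,g)\mapsto g^{-1}\delta(a),$$
is algebraic, being a restriction of the horizontal derivative of $P\to\check\Omega$. It is equivariant, so all its fibres have dimension $\dim\mathbf G-e$.

The first application is of a kind familiar from the study of likely intersections ([ES], [KU]).

**Proposition 3.3.** *Let $a_0\in W$ lie over $Y\setminus\Sigma$, and let $A\subset T$ be a linear subspace with $\dim A\ge e$. Then there are points $a\in W$, arbitrarily close to $a_0$, such that*
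$$d\delta(T_aW)+(A\times0)=T_{\delta(a)}M_j .$$

*Proof.* We may assume $\dim A=e$. Put $B=\delta(a_0)+(A\times0)\subset T\times C_j$, and let $U$ be an irreducible component of the germ of $\delta^{-1}(B)$ at $a_0$.

The projection $\pi$ is injective on $U$. Moreover $U\times\{1\}$ lies in $\Delta^{-1}(B)$, which has dimension $\dim\mathbf G$. By Corollary 3.2, $U$ is a point.

Thus $(a_0,0)$ is isolated in its fibre for the map
$$W\times A\to T\times C_j,\qquad (a,x)\mapsto\delta(a)-(x,0).$$
Source and target have the same dimension, so the Jacobian of this map does not vanish identically near $(a_0,0)$. $\square$

**Corollary 3.4.** *For $y$ in a nonempty open subset of $Y$, the space $T_yY$ is spanned by vectors lying in the closures of the characteristic components.*

*Proof.* Let $A$ be a linear space of dimension $d_l\ge c$ consisting of vectors of rank at most $l$. Apply Proposition 3.3 to the zero section. Identifying $T_yY$ with its image in $T$, we get $T_yY+A=T$ on a nonempty open set.

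At such a point choose a projection $T\to T_yY$ whose kernel lies in $A$. By (d), the image of $C_1$ spans $T_yY$ and consists of vectors of rank at most $l+1$. Finally, remove from the open set the images of those components of the locus of rank at most $l+1$ which do not dominate $Y$. $\square$

From now on $W$ is a characteristic component. Choose a point $a_0\in W$ over $Y\setminus\Sigma$ with $\dim\mathcal D_{a_0}=h$, and let $U$ be the germ at $a_0$ of its null leaf. After composing $f$ with an element of $G$, we may assume
$$\delta(a_0)=o:=(0,\alpha).$$

Let $Q\subset\mathbf G$ be the stabilizer of $o$. Then $\Delta^{-1}(o)$ is a principal $Q$-bundle over $W$. Let $V$ be its connected component through $(a_0,1)$. It is smooth and irreducible of dimension $\dim\mathbf G-e$, and it maps onto $W$.

By Lemma 2.2, for $a\in U$ we have $\delta(a)=t_a\,o$, where $t_a$ is the translation by a vector of $\mathcal N_\alpha$. Hence $(a,t_a)\in V$.

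**Proposition 3.5.**

1. *The points $(a,t_a)$, $a\in U$, are Zariski dense in $V$. In particular $U$ is Zariski dense in $W$.*
2. *Let $\tau:\pi_1(Y)\to H$ be a homomorphism to a connected semisimple group such that $(\rho,\tau)$ is Zariski dense in $\mathbf G\times H$. Let $P_\tau$ be its flat principal bundle. Then $U\times\{1\}$ is Zariski dense in $P_\tau|_W$.*

*Proof.* (1) Suppose that these points lie in a proper subvariety $V_1\subset V$. Regard $\mathcal N_\alpha$ as a group of translations, acting on $P$ on the right. Since $(a,1)=(a,t_a)\,t_a^{-1}$, the germ $U\times\{1\}$ lies in the constructible set $V_1\cdot\mathcal N_\alpha$. By (2),
$$\dim(V_1\cdot\mathcal N_\alpha)<\dim\mathbf G-e+q_j\le\dim\mathbf G+\dim U .$$
As $\dim U>0$ and $\pi$ is injective on $U$, this contradicts Corollary 3.2.

(2) It suffices to show that the points $(a,t_a,1)$ are dense in the irreducible variety $V\times_WP_\tau$. Otherwise the same count shows that $U\times\{(1,1)\}$ lies in a subvariety of $(P\times_YP_\tau)|_W$ of dimension less than $\dim U+\dim\mathbf G+\dim H$. By Theorem 3.1, $U$ would lie in a proper subvariety of $W$, contrary to part (1). $\square$

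## 4. Proof of Theorem 1.2

A *spectral datum* of rank $N$ on $Y$ is a tuple of sections $s_i\in H^0(Y,S^i\Omega^1_Y)$, $1\le i\le N$, which at each point $y$ are the elementary symmetric functions of $N$ covectors $\omega_1,\dots,\omega_N\in T_y^\vee Y$. We need the following result.

**Theorem 4.1** ([HLM, Theorem 1.2]). *Suppose that every spectral datum of rank $N$ on a projective manifold is zero. Then every reductive representation of its fundamental group in $GL_N(\mathbb C)$ is rigid, and is conjugate to one with values in $GL_N(\mathcal O_F)$ for a number field $F$. Every reductive representation of rank $N$ over a non-archimedean local field is bounded.*

*Proof of (1).* Let $s\in H^0(Y,S^d\Omega^1_Y)$ with $d\ge1$, viewed as a function on $T_Y$. Let $W$ be a characteristic component.

By Proposition 2.4, $|s|^2$ is constant on $U$, and therefore so is $s$. By Proposition 3.5, $s$ is constant on $W$. Being homogeneous of positive degree, it vanishes on $W$.

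For a spectral datum, it follows that every $\omega_i$ vanishes on the vectors of $T_yY$ which lie in the closure of a characteristic component. By Corollary 3.4 the datum vanishes on an open set, hence everywhere. Now apply Theorem 4.1.

*Proof of (2).* Both $\mathbf G$ and $H$ are adjoint and simple. By Goursat's lemma, the Zariski closure of the image of $(\rho,\tau)$ is either the graph of an isomorphism or all of $\mathbf G\times H$. We assume the latter and show that $\tau$ is bounded.

The representation $\mathrm{Ad}\circ\tau$ on $\mathfrak h=\mathrm{Lie}(H)$ is irreducible, and rigid by (1). By Simpson's theorem [Si, Lemma 4.5] it underlies a polarized complex variation of Hodge structure. Write its flat connection as $\nabla+\theta+\theta^*$, where $\theta$ is the Higgs field and $\nabla$ is the Chern connection of the Hodge metric on the Higgs bundle.

Consider the holomorphic section $s(a)=\theta(a)$ of the endomorphism bundle of the Higgs bundle, pulled back to $T_Y$. Let $\xi$ be a $(1,0)$-vector on $T_Y$, and put $\zeta=d\pi(\xi)$. The curvature of $\nabla$ on $(\zeta,\bar\zeta)$ is $-[\theta(\zeta),\theta(\zeta)^*]$, and $[\theta(\zeta),s]=0$. Therefore
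$$\partial\bar\partial|s|^2(\xi,\bar\xi)=|\nabla_\xi s|^2+\big|[\theta(\zeta)^*,s]\big|^2. \tag{3}$$
By the Cauchy–Schwarz inequality, $\log|s|^2$ is plurisubharmonic.

Let $W$ be a characteristic component. By Proposition 2.4, $|s|^2$ is constant on $U$. So both terms in (3) vanish for $\xi$ tangent to $U$. Together with $\nabla_{\bar\xi}s=0$ and $[\theta(\zeta),s]=0$, this says that $s|_U$ is parallel for the flat connection. In the flat trivialization, $\theta(a)$ is thus a constant $s_0\in\mathrm{End}(\mathfrak h)$ for $a\in U$.

Let $F^\bullet$ be the Hodge filtration on the flat bundle with fibre $\mathrm{End}(\mathfrak h)$. Then $\theta(a)\in F^{-1}$, and its class defines a holomorphic bundle map
$$\vartheta:T_Y\to F^{-1}/F^0 .$$
The filtration and $\vartheta$ are algebraic by GAGA. Hence
$$\{(a,g)\in P_\tau|_W:\ g\cdot s_0\in F^{-1},\quad g\cdot s_0\equiv\vartheta(a)\bmod F^0\}$$
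is Zariski closed. It contains $U\times\{1\}$, so by Proposition 3.5 it is all of $P_\tau|_W$.

Comparing the points $(a,g)$ and $(2a,g)$ gives $\vartheta(a)=\vartheta(2a)$. Thus $\vartheta$ vanishes on $W$. By Corollary 3.4, $\vartheta=0$, that is, $\theta=0$. The Hodge metric is then flat, and $\tau$ is bounded.

*Proof of (3).* By (1), $\mathrm{Ad}\circ\tau$ is integral. If all Galois conjugates of $\tau$ were bounded, its image would be finite, and so not Zariski dense. Hence (2) applies to one of the conjugates. $\square$

## 5. Proof of Theorem 1.3

We use a theorem of Mok [M3] and Korevaar–Schoen [KS]. If the fundamental group of a compact Kähler manifold does not have property (T), then the manifold carries a nonzero holomorphic 1-form with values in a flat unitary bundle of Hilbert spaces.

Let $\eta$ be such a form on $Y$, and let $W$ be a characteristic component. By Corollary 3.4, we reach a contradiction if we show that $\eta(a)=0$ for all $a\in W$.

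By Proposition 2.4, $|\eta(a)|^2$ is constant on $U$. A holomorphic map to a Hilbert space with constant norm is constant. So for every local flat section $v$, the holomorphic function
$$\eta_v(a)=\langle\eta(a),v\rangle$$
is constant on $U$. These functions need not be algebraic, so the density of $U$ is not enough. We use their differentials.

The 1-jets of the local 1-forms $\eta_v$ generate a subsheaf of the jet bundle $J^1\Omega^1_Y$. This subsheaf is globally defined. It is coherent by the Noether property of coherent analytic sheaves, and hence algebraic.

The differential of $\eta_v$ at a point of $T_Y$ depends linearly on the 1-jet of the form, and algebraically on the point. Therefore, over a dense Zariski open subset $W_1\subset W$, the differentials $d(\eta_v|_W)$ span an algebraic subbundle $\mathcal K\subset T^\vee W_1$. We shall prove that $\mathcal K=0$.

Choose $\beta\in\mathcal N_\alpha$ of rank one, and consider the flag
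$$B^-=\mathcal N_{\alpha+\beta}\times0\ \subset\ B=\mathcal N_\alpha\times0\ \subset\ E=T_oM_j=T\times T_\alpha C_j .$$
A point $p=(a,g)\in V$ defines an injection
$$\iota_p=g^{-1}\circ d\delta:\ T_aW\to E .$$
It depends algebraically on $p$, being the horizontal derivative of $\Delta$. For $u\in Q^0$ we have $\iota_{pu}=u^{-1}\iota_p$.

Let $V'\subset V$ be the Zariski open set of points over $W_1$ at which
$$\operatorname{im}\iota_p+B^-=E. \tag{4}$$

**Claim.** *$V'$ is not empty.*

By (1), $\dim B^-=q_{j+1}\ge e$. Proposition 3.3 gives a point $a$ close to $a_0$ at which $d\delta(T_aW)$ is transverse to $\mathcal N_{\alpha+\beta}\times0$. Write $\delta(a)=(z,\alpha')$.

By Lemma 7.2(1), $\alpha'=k\alpha$ for some $k\in\mathbf K$ close to $1$ which fixes $\mathcal N_\alpha$ pointwise. Let $g$ be $k$ followed by the translation by $z$. Then $(a,g)$ lies in $V$ and satisfies (4). So (4) defines a nonempty Zariski open subset of the irreducible variety $V$, and the claim follows.

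On $V'$ the spaces $\iota_p^{-1}(B)$ have constant dimension. Hence the condition
$$\mathcal K_a\ \text{ annihilates }\ \iota_p^{-1}(B) \tag{5}$$
is Zariski closed in $V'$. At a point $p=(a,t_a)$ of $V'$ with $a\in U$, we have $\iota_p^{-1}(B)=\mathcal D_a=T_aU$, so (5) holds. By Proposition 3.5(1), it holds on all of $V'$.

Fix $p=(a,g)\in V'$, and put $E_0=\operatorname{im}\iota_p$. Regard an element $\phi\in\mathcal K_a$ as a linear form on $E_0$. For $u$ in the dense open set $O=\{u\in Q^0:\ pu\in V'\}$, conditions (4) and (5) read
$$E_0+uB^-=E,\qquad\phi(E_0\cap uB)=0 .$$
By the second condition, $\phi$ extends to a form $\phi_u$ on $E$ which vanishes on $uB$. By the first, $\phi_u$ is the only extension of $\phi$ vanishing on $uB^-$.

Let $Q_1$ be the identity component of the stabilizer of $B^-$ in $Q$. Uniqueness gives $\phi_u=\phi_1$ for $u\in O\cap Q_1$. This set contains $1$, so it is dense in $Q_1$. Thus $\phi_1$ vanishes on $uB$ for every $u\in Q_1$. These subspaces span $E$ by Lemma 7.2(2), so $\phi=0$.

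We have shown that $\mathcal K=0$. The functions $\eta_v$ are therefore locally constant on $W$. Being homogeneous of degree one, they vanish there. $\square$

## 6. Proof of Corollary 1.4

(1) The deduction follows Margulis [Ma]. Let $\Lambda$ be the image of $\rho$. By Theorem 1.2(1), the traces of $\mathrm{Ad}\,\Lambda$ are algebraic integers and generate a number field $F\subset\mathbb R$.

Vinberg's theorem [Vi] says that the adjoint action of a Zariski dense subgroup of a semisimple group can be defined over any integrally closed Noetherian ring containing its traces. So $\Lambda$ preserves an $\mathcal O_F$-lattice in an $F$-form of the vector space $\mathrm{Lie}(G)$. Its Zariski closure $\mathbf G$ is then defined over $F$.

Let $\gamma$ be an automorphism of $\mathbb C$ which is not the identity on $F$. Isomorphisms of algebraic groups preserve adjoint traces, so $\rho^\gamma$ is not of the form $\varphi\circ\rho$. By Theorem 1.2(2) it is bounded.

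Its image then lies in a compact real form, so its adjoint traces are real and $\gamma(F)\subset\mathbb R$. The closure of this image in $\mathbf G^\gamma(\mathbb R)$ is compact, hence real algebraic, and it is Zariski dense. So $\mathbf G^\gamma(\mathbb R)$ is compact.

By the theorem of Borel and Harish-Chandra, the stabilizer in $G$ of the $\mathcal O_F$-lattice is an arithmetic lattice. It contains $\Lambda$.

(2) The monodromy $\rho'$ of $f'$ is Zariski dense in the noncompact group $G'=\mathrm{Aut}(\Omega')^0$, hence unbounded. Thus $\rho'=\varphi\circ\rho$. Taking identity components of real Zariski closures gives $\varphi(G)=G'$.

So $\varphi$ induces an equivariant homothety $\Phi:\Omega\to\Omega'$, which is holomorphic or antiholomorphic. The maps $f'$ and $\Phi\circ f$ are harmonic and equivariant for the same Zariski dense representation, so they coincide [Co]. Since $f'$ is holomorphic and $f$ is not constant, $\Phi$ is holomorphic. $\square$

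## 7. Elementary lemmas

Here we prove the two auxiliary statements used above and give the example announced in the introduction. The first argument is standard in the theory of Shafarevich maps [Ko].

**Lemma 7.1.** *There is a countable union $\Sigma$ of proper subvarieties of $Y$ with the following property. If $Y'\subset Y$ is an irreducible subvariety of positive dimension not contained in $\Sigma$, then $\rho(\pi_1(Y'_{\rm reg}))$ is Zariski dense in $\mathbf G$.*

*Proof.* The irreducible subvarieties of $Y$ are the fibres of countably many algebraic families. After stratifying the bases, we may assume that in each family the smooth loci of the fibres form a topologically locally trivial fibration $\mathcal U\to S$ of smooth irreducible varieties. Let $\Sigma$ be the union of the closures of the images of those $\mathcal U$ which do not dominate $Y$.

If $Y'\not\subset\Sigma$, its family dominates $Y$. Then $\rho(\pi_1(\mathcal U))$ is Zariski dense, and it normalizes $\rho(\pi_1(Y'_{\rm reg}))$. Since $\mathbf G$ is adjoint and simple, the latter group is Zariski dense or trivial.

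If it were trivial, $f$ would give a bounded holomorphic map $Y'_{\rm reg}\to\mathbb C^n$. Such a map is constant, whereas $f$ is an immersion. $\square$

**Lemma 7.2.**

1. *Let $\alpha\in C_j$. The elements $\exp D(x,\alpha)\in\mathbf K$, $x\in T$, fix $\mathcal N_\alpha$ pointwise. The map $x\mapsto\exp D(x,\alpha)\,\alpha$ from $T$ to $C_j$ is a submersion at $0$.*
2. *In the notation of section 5, the subspaces $uB$, $u\in Q_1$, span $E$.*

*Proof.* (1) For $\zeta\in\mathcal N_\alpha$ we have $D(x,\alpha)\zeta=D(\zeta,\alpha)x=0$. The derivative of the map at $0$ is $x\mapsto D(x,\alpha)\alpha=D(\alpha,\alpha)x$, and its image is $T_\alpha C_j$ by (e).

(2) Let $E'$ be the span. It is stable under $Q_1$ and contains $(\beta,0)$.

Apply (1) to $\beta$. The elements $\exp D(x,\beta)$ fix $\mathcal N_\beta$ pointwise, and $\mathcal N_\beta$ contains both $\alpha$ and $\mathcal N_{\alpha+\beta}$. So these elements lie in $Q_1$. They move $\beta$ through an open subset of $C_1$, and such a subset spans $T$. Hence $T\times0\subset E'$.

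The flow of the field $\frac12\{z,\alpha,z\}$ fixes $o$. At time $t$ it acts on $E$ by
$$(\zeta,w)\mapsto(\zeta,\ w+tD(\alpha,\alpha)\zeta).$$
It fixes $B$ pointwise, so it lies in $Q_1$. Applying it to $T\times0$ shows that $E'$ contains $0\times\operatorname{im}D(\alpha,\alpha)=0\times T_\alpha C_j$. Thus $E'=E$. $\square$

**Example 7.3.** Let $X=\Omega/\Gamma$ be smooth and compact, with $\Gamma\subset G$, and let $C$ be a curve of genus two. For $2\le m\le n/2$, let $Y\subset X\times C$ be a general complete intersection of very ample divisors, of dimension $m$.

Passing through a given point, tangentially to the direction of $C$, imposes $2(n+1-m)$ conditions on $Y$. This number exceeds $\dim(X\times C)=n+1$. So $Y\to X$ is an immersion, of codimension $n-m$.

By the Lefschetz theorem $\pi_1(Y)=\Gamma\times\pi_1(C)$, and the monodromy $\Gamma$ is Zariski dense. The quotient $\pi_1(C)$ shows that $\pi_1(Y)$ is not superrigid and does not have property (T).
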